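\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{define}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{construction}[thm]{Construction}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Bilipschitz classes of separated nets in amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle Gromov's question on separated nets for all finitely generated groups. The separated nets of an infinite, finitely generated group are all bilipschitz equivalent if and only if the group is non-amenable or virtually cyclic. In every other case there are continuum many bilipschitz classes. Following Dymond and Kalu\v za, we build the nets by placing finite obstructions at rapidly growing distances from the identity. To find such obstructions in an arbitrary amenable group, we replace rescaling and differentiation by an energy argument based on harmonic cocycles.
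\end{abstract}

\noindent\textbf{\textit{MSC classes:}} 20F65, 51F30, 43A07, 52C23

\section{Introduction}

This article concerns the extent to which a group determines the metric structure of its evenly spread subsets.

\begin{define}
A subset $X$ of a metric space is a \emph{separated net} if distances between distinct points of $X$ are bounded away from zero and $\dist(\cdot,X)$ is bounded. Two separated nets are \emph{bilipschitz equivalent}, or \emph{BL equivalent}, if some bijection between them is bilipschitz.
\end{define}

Gromov~\cite{Grom} asked when all separated nets of a space are BL equivalent. For non-amenable groups with a word metric they always are, by a theorem of Whyte~\cite{Whyte}. The same is easily seen for $\Z$. In contrast, Burago and Kleiner~\cite{BK} and McMullen~\cite{McM} found non-equivalent nets in $\R^d$, $d\geq2$, and Magazinov~\cite{Mag} showed that there are continuum many classes. Dymond and Kalu\v za~\cite{DK} obtained uncountably many classes among the nets which can be moved onto $\Z^d$ with arbitrarily slowly growing displacement. For the present state of the Euclidean theory, see~\cite{SS,Haynes}.

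Among other amenable groups, progress has been made family by family. Non-equivalent nets exist in nilpotent groups~\cite{DKLL}, in lattices of SOL, solvable Baumslag--Solitar groups and certain relatives~\cite{DN}, and in various lamplighter groups~\cite{Dym,GT}. The proofs either differentiate a mapping between scaling limits or rely on a description of all quasi-isometries of the group. Neither tool is available in general, and it has remained open whether Whyte's theorem has a converse. To our knowledge, the answer was not known for Grigorchuk's group or for solvable groups in general.

\subsection*{Sparse obstructions.}
We follow the strategy of \cite[Section~6]{DK}. There, $\Z^d$ is altered only on a sequence of finite patches, which are increasingly hard to map onto unaltered parts of the lattice. A patch keeps this property wherever it is placed. If two nets carry their patches at very different distances from the origin, then a bilipschitz bijection would have to match infinitely many patches with unaltered regions, which is impossible.

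This scheme makes sense in every group, and reduces the problem to finding the patches. In~\cite{DK} they come from a density on $[0,1]^d$ which is not the Jacobian of a bilipschitz mapping. Most of our work goes into replacing that ingredient.

\subsection*{Structure of the Paper and Main Results}
Our main result is the following characterisation.

\begin{thm}\label{thm:main}
Let $G$ be an infinite, finitely generated group. If $G$ is non-amenable or virtually cyclic, then all separated nets of $G$ are BL equivalent. Otherwise they form continuum many BL equivalence classes.
\end{thm}

\begin{cor}\label{cor:cover}
Let $M$ be a closed, connected Riemannian manifold with infinite fundamental group. All separated nets of its universal cover are BL equivalent if and only if $\pi_1(M)$ is non-amenable or virtually cyclic.
\end{cor}

Sections~\ref{sec:prelim}--\ref{sec:colour} prepare the tools. In Section~\ref{sec:finite} we obtain the patches. Here $X_0\ni1$ denotes a fixed maximal subset of $G$ with pairwise distances greater than $40$.

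\begin{thm}\label{thm:finite}
Let $G$ be a finitely generated amenable group which is not virtually $\Z^d$ for any $d\in\{0,1,2\}$. For every $L\geq1$ there is a finite set $Z\subseteq G\setminus X_0$ such that no bijection $G\to G\setminus Z$ is $L$-bilipschitz.
\end{thm}

In Section~\ref{sec:plant} we place the patches. This yields the next statement, which extends the theorem of~\cite{DK} quoted above and from which Theorem~\ref{thm:main} follows.

\begin{thm}\label{thm:family}
Let $G$ be as in Theorem~\ref{thm:finite} and let $\phi\colon[0,\infty)\to(0,\infty)$ be increasing and unbounded. There are separated nets $X_I\subseteq G$, $I\subseteq\N$, such that $X_I$ and $X_{I'}$ are BL non-equivalent whenever $I\triangle I'$ is infinite. Moreover, for each $I$ some bijection $G\to X_I$ displaces every $x$ by at most $\phi(\dist(1,x))$.
\end{thm}

\section{Preliminaries and Notation.}\label{sec:prelim}

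\paragraph{The group.} Until the proof of Theorem~\ref{thm:main}, $G$ is as in Theorem~\ref{thm:finite}. We fix a finite symmetric generating set $S\not\ni1$ and use the left-invariant word metric. We write $|x|=\dist(1,x)$, and $B(x,r)$, $B(F,r)$ for closed balls and neighbourhoods. Let $\partial F=\{x\in F\colon xS\not\subseteq F\}$. A \emph{F\o lner sequence} is a sequence $F=F_n$ of finite sets with $|\partial F|/|F|\to0$. For fixed $r$, both $B(F,r)$ and $\{x\colon B(x,r)\subseteq F\}$ then differ from $F$ by $o(|F|)$ points. Passing to components, one finds F\o lner sequences of connected sets.

The letters $c,C$ denote positive constants which may change from line to line. They depend only on $G$, $S$, the cocycle $b$ fixed below and the Lipschitz constant under consideration. Further dependence is shown by subscripts.

\paragraph{Gradients and flows.} Let $H$ be a real Hilbert space. On $H^S$ we use the inner product obtained by averaging over $S$, with norm $|\cdot|$. For $u\colon G\to H$ put $\nabla u(x)=(u(xs)-u(x))_{s\in S}$. The $\ell^2$ norm over $G$ is denoted by $\|\cdot\|$. A field $z\colon G\to H^S$ is \emph{antisymmetric} if $z(xs)_{s^{-1}}=-z(x)_s$, and is a \emph{flow} if in addition $\sum_sz(x)_s=0$ for all $x$. Finitely supported flows are orthogonal to all gradients.

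A \emph{cocycle} of an orthogonal representation $\pi$ on $H$ is a mapping $b\colon G\to H$ with $b(xy)=b(x)+\pi(x)b(y)$. It is \emph{harmonic} if $\sum_sb(s)=0$, that is, if $\nabla b$ is a flow. It is \emph{normalised} if the constant function $|\nabla b|$ equals $1$.

We use three known facts.
\begin{enumerate}[(F1)]
\item By Gromov's polynomial growth theorem in the form of~\cite{vDW}, $|B(1,r)|\geq cr^3$. Hence Varopoulos' inequality $\|u\|_{\ell^6}\leq C\|\nabla u\|$ holds for finitely supported $u$; see~\cite{CSC}.
\item Every harmonic function $u$ on $G$ with $\|\nabla u\|<\infty$ is constant~\cite{MS}. Equivalently, the space of antisymmetric $\ell^2$ fields is the orthogonal sum of the closure of $\{\nabla w\colon w\text{ finitely supported}\}$ and the closure of the finitely supported flows.
\item Being infinite and amenable, $G$ has a non-zero harmonic cocycle. This is due to Mok, Korevaar--Schoen and Shalom; see \cite[Appendix]{Oz}.
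\end{enumerate}

\paragraph{Averages.} Fix a non-principal ultrafilter $\mc U$ on $\N$. Given a F\o lner sequence $F=F_n$, random finite sets $D=D_n$ and random functions $q=q_n$, put
\[
\M_D[q]=\lim_{n\to\mc U}\frac1{|F_n|}\,\E\sum_{y\in D_n}q_n(y).
\]
We usually suppress $n$. The following observation will be used without comment. Suppose that a random mapping $f$ is at most $C$-to-one and sends $D$ into $B(F,r)$ for a fixed $r$. Then $\M_D[q\circ f]\leq C\sup_x\E q(x)$ for every random $q\geq0$. No independence of $f$ and $q$ is needed for this.

\paragraph{Slow functions.} A random function $\psi$ on $G$ is \emph{$\varepsilon$-slow} if $\PP(\psi(x)\neq\psi(xs))\leq\varepsilon$ for all $x\in G$ and $s\in S$. It is then constant on $B(x,r)$ with probability at least $1-C_r\varepsilon$. A random partition is $\varepsilon$-slow if the function sending a point to its part is so. A \emph{tiling} is a random partition $\mc T$ of $G$ into connected sets whose sizes have a deterministic bound. The tile containing $x$ is $\mc T(x)$. The next lemma is standard; compare~\cite{BLPS}.

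\begin{lemma}
For every $\varepsilon>0$ there is an $\varepsilon$-slow tiling.
\end{lemma}
\begin{proof}
Take a finite $A\neq\emptyset$ with $|sA\triangle A|\leq\varepsilon|A|$ for $s\in S$. Give the points of $G$ independent uniform labels in $[0,1]$ and send $x$ to the point of $xA$ with least label. This mapping is $\varepsilon$-slow and its fibres have at most $|A|$ points. Split them into components.
\end{proof}

\subsection*{A dichotomy for harmonic cocycles.}
Let $\gamma_t$ be the simple random walk on $G$ started at $1$. The covariance argument below follows the approach of Erschler and Ozawa~\cite{EO}.

\begin{lemma}\label{lem:dich}
At least one of the following holds.
\begin{enumerate}[(A)]
\item Some normalised harmonic cocycle $b$ satisfies $\PP\bigl(\bigl||b(\gamma_t)|^2-t\bigr|>t/2\bigr)\leq10^{-5}$ for all large $t$.
\item Some finite-dimensional space $\mc L$ of functions on $G$ contains $\ip{b(\cdot)}{\xi}$ for every harmonic cocycle $b$ and every vector $\xi$. Moreover, there is a finitely supported $m\colon G\to\R$ with sum $1$ such that, for each $\ell\in\mc L$, the number $\sum_am(a)|\nabla\ell|^2(xa)$ is independent of $x$ and at least $c\sup|\nabla\ell|^2$.
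\end{enumerate}
\end{lemma}
\begin{proof}
Let $b$ be normalised and harmonic. Then $b(\gamma_t)$ is a martingale, with covariance operator $Q_t=\sum_{j<t}\E\,\pi(\gamma_j)Q_1\pi(\gamma_j)^*$. By the mean ergodic theorem in the space of Hilbert--Schmidt operators, $Q_t/t$ converges to a positive compact operator $Q$ which commutes with $\pi$. The process $|b(\gamma_t)|^2-t$ is also a martingale. Its increments
\[
-2\ip{b(\gamma_j^{-1})}{b(s)}+|b(s)|^2-1,\qquad s=\gamma_j^{-1}\gamma_{j+1},
\]
have second moment at most $8\|Q_j\|_{\mathrm{op}}+O(1)$. Its variance is therefore at most $(4\|Q\|_{\mathrm{op}}+o(1))t^2$. If $\|Q\|_{\mathrm{op}}\leq10^{-7}$ for some $b$, Chebyshev's inequality gives (A).

Suppose there is no such $b$. Then the projection of any harmonic cocycle to the kernel of its operator $Q$ vanishes. So the cocycle takes values in an orthogonal sum of finite-dimensional irreducible representations. Let $b_1,\dots,b_N$ be normalised harmonic cocycles of pairwise inequivalent such representations. By Schur's lemma, the operator $Q$ of $N^{-1/2}\bigoplus b_i$ is block diagonal, of norm at most $1/N$. Thus only finitely many irreducible representations occur. Let $\pi_0$ be their sum, and let $\mc L$ be the span of the functions $\ip{b(\cdot)}\xi$ with $b$ a cocycle of $\pi_0$. This space is finite-dimensional, hence closed under pointwise limits, and the first part of (B) follows.

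For $\ell\in\mc L$, the value $|\nabla\ell|^2(x)$ is a linear function of $(\pi_0\otimes\pi_0)(x)$. The projection onto the invariant vectors of $\pi_0\otimes\pi_0$ is a polynomial, with value $1$ at $1$, in the symmetric matrix $\E(\pi_0\otimes\pi_0)(\gamma_1)$. Expanding it gives $m$ for which the sum in (B) is the Haar integral of $|\nabla\ell|^2$ over $\overline{\pi_0(G)}$. This integral is a positive definite quadratic form on $\mc L$, because $\ell(1)=0$. The lower bound follows since $\dim\mc L<\infty$.
\end{proof}

We now fix a normalised harmonic cocycle $b$, chosen as in (A) if (A) holds. Let $W$ be the centred Gaussian process on $H$ with $\E W(\xi)W(\xi')=\ip\xi{\xi'}$, and put
\[
v(x)=W(b(x)),\qquad \osc_r(x)=\max_{B(x,r)}|v-v(x)|.
\]
Every moment of $\osc_r(x)$ is finite and independent of $x$.

\section{Two kinds of slow oscillation.}\label{sec:signs}

The density of our patches will vary according to a slow random sign $\psi$. In this section we construct signs for which $\psi\nabla v$ is almost a gradient, and signs for which it is far from every gradient.

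\begin{define}
A \emph{sign sequence} is a sequence of random functions $\psi_k\colon G\to\{-1,1\}$, defined jointly with $v$, such that
\begin{enumerate}[(a)]
\item $\psi_k$ is $\varepsilon_k$-slow, where $\varepsilon_k\to0$;
\item $\E[\psi_k(x)\mid v]=0$ for all $x$;
\item for each $k$, $\E\psi_k(x)\psi_k(x')=0$ whenever $\dist(x,x')$ is large enough.
\end{enumerate}
A \emph{selector} is a random function $\kappa$ from $G$ to a finite set $\mc K\subseteq\N$, independent of all randomness used to define $v$ and $(\psi_k)$. It determines the sign $\psi(x)=\psi_{\kappa(x)}(x)$.

A statement holds for \emph{fine selectors} if there are $k_0$ and numbers $\varepsilon(\mc K)>0$ such that it holds whenever $\min\mc K\geq k_0$ and $\kappa$ is $\varepsilon(\mc K)$-slow. It holds for \emph{arbitrarily fine selectors} if, for every choice of $k_0$ and $\varepsilon(\cdot)$, it holds for some such selector.
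\end{define}

For example, given $\varepsilon>0$, the sign $\psi$ is $\varepsilon$-slow for fine selectors.

\begin{lemma}\label{lem:cancel}
Let $(\psi_k)$ be a sign sequence and $\tau>0$. For every F\o lner sequence and all random $q\colon G\to[-1,1]$,
\[
|\M_F[\psi_kq]|\leq\tau+C_{k,\tau}\M_F[|\nabla q|].
\]
\end{lemma}
\begin{proof}
Choose $N\geq\tau^{-2}$ and $a_1,\dots,a_N\in G$ so far apart that the $\psi_k(xa_i)$ are uncorrelated. We may replace $(\psi_kq)(x)$ by $\frac1N\sum_i(\psi_kq)(xa_i)$ without changing the average. Replacing each $q(xa_i)$ by $q(x)$ then costs at most $C_{k,\tau}\M_F[|\nabla q|]$. Finally, $\E|\frac1N\sum_i\psi_k(xa_i)|\leq\tau$.
\end{proof}

The first kind of sign imitates the laminates of homogenisation theory.

\begin{lemma}\label{lem:laminate}
There are a sign sequence $(\psi_k)$ and random functions $h_k\colon G\to[0,k]$ with $\sup_x\E|\nabla h_k-\psi_k\nabla v|^4(x)\to0$.
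\end{lemma}
\begin{proof}
Independently of $v$, take a $k^{-5}$-slow tiling $\mc T_k$ and give its tiles independent uniform labels $U_T\in[0,1)$. Put $t(x)=v(x)/k+U_{\mc T_k(x)}$ and $h_k(x)=k\dist(t(x),\Z)$. Let $\psi_k(x)=1$ exactly when $t(x)\in[0,\frac12)+\Z$. Properties (b) and (c) are clear.

With probability at least $1-C/k$, the points $x$ and $xs$ share a tile and no point of $\frac12\Z$ lies between $t(x)$ and $t(xs)$. In that case $\psi_k(x)=\psi_k(xs)$ and $(\nabla h_k-\psi_k\nabla v)(x)_s=0$. The latter quantity is at most $2\osc_1(x)$ in absolute value whenever the points share a tile, and at most $k+\osc_1(x)$ always. Its fourth moment is thus at most $Ck^{-1/2}$.
\end{proof}

The second kind does not exist on $\Z$. It comes from the following estimate.

\begin{lemma}\label{lem:bump}
For every $\varepsilon>0$ there are a finitely supported $\chi\colon G\to\R$ and a finitely supported flow $z\colon G\to H^S$ with $\|\chi\|=\|z\|=1$, $\|\nabla\chi\|\leq3\varepsilon$ and $\ip{\chi\nabla b}z\geq c$.
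\end{lemma}
\begin{proof}
Choose a finite $A_0\neq\emptyset$ with $\|\nabla1_{A_0}\|^2\leq\varepsilon^2|A_0|$. Consider the ratio $\|\nabla u\|^2/|A|^{1/3}$, where $|A|\geq|A_0|$ and $u$ is finitely supported with $u\geq1$ on $A$. Its infimum is positive by (F1). Fix $(A,u)$ within a factor $2$ of the infimum and put $N=|A|$, $\mu=\|\nabla u\|^2$. Comparison with $(A_0,1_{A_0})$ gives $\mu\leq2\varepsilon^2N$. Comparison with $(\{q\geq t\},q/t)$ gives
\begin{equation}\label{eq:level}
|\{q\geq t\}|\leq N\max\Bigl\{1,\Bigl(\frac{2\|\nabla q\|^2}{t^2\mu}\Bigr)^3\Bigr\}
\end{equation}
for all finitely supported $q$ and $t>0$. Let $\chi=\min\{1,(2u-1)_+\}$. Then $\chi=1$ on $A$, $\|\nabla\chi\|^2\leq4\mu\leq8\varepsilon^2\|\chi\|^2$, and the support of $\chi$ has at most $512N$ points.

Write $\bar\chi(x)_s=\frac12(\chi(x)+\chi(xs))$. The field $\bar\chi\nabla b$ is the antisymmetric part of $\chi\nabla b$, and $N/4\leq\|\bar\chi\nabla b\|^2\leq CN$. Let $w\colon G\to H$ be finitely supported and put $e=\nabla w-\bar\chi\nabla b$ and $\delta=\|e\|/\sqrt N$. By (F2), it suffices to show that $\delta\geq c$ and then to normalise $\chi$. We may assume $\delta\leq1$, so that $\|\nabla w\|^2\leq CN$.

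For $\theta\in(0,1)$ let $\Pi$ be the nearest point projection of $H$ onto the ball about $0$ of radius $t=\theta\sqrt{N/\mu}$. Split $w=w_1+w_2$ with $w_1=\Pi\circ w$. Since $\nabla b$ is a flow, $\ip{\nabla(\chi w_1)}{\nabla b}=0$, and the product rule gives
\[
|\ip{\nabla w_1}{\bar\chi\nabla b}|\leq t\sum_x|\nabla\chi|(x)\leq Ct\sqrt{\mu N}=C\theta N.
\]
By~\eqref{eq:level} applied to $|w|$, the support of $w_2$ has at most $C\theta^{-6}N$ points. The mapping $\mathrm{id}-\Pi$ is monotone and $1$-Lipschitz. As $\nabla w=\bar\chi\nabla b+e$ with $\bar\chi\geq0$, it follows that
\[
\ip{\nabla w_2(x)_s}{\nabla b(x)_s}\geq-|e(x)_s|\,|\nabla b(x)_s|
\]
on every edge. Using $\ip{\nabla w_2}{\nabla b}=0$ and summing over the edges which meet the support of $w_2$, we get
\[
\ip{\nabla w_2}{\bar\chi\nabla b}=-\ip{\nabla w_2}{(1-\bar\chi)\nabla b}\leq C\delta\theta^{-3}N.
\]
On the other hand $\ip{\nabla w}{\bar\chi\nabla b}\geq N/4-C\delta N$. Hence $\frac14\leq C\theta+C\delta\theta^{-3}$, and a small fixed $\theta$ yields $\delta\geq c$.
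\end{proof}

\begin{lemma}\label{lem:nongrad}
There are a sign sequence and $c_0>0$ such that, for fine selectors,
\[
\M_F[|\psi\nabla v+\nabla U|^2]\geq c_0
\]
for every F\o lner sequence and all random $U\colon G\to\R$.
\end{lemma}
\begin{proof}
Take $\chi_k,z_k$ from Lemma~\ref{lem:bump} with $\varepsilon=1/k$. Let $(\xi_a)_{a\in G}$ be independent standard Gaussians, independent of $W$, and let $\psi_k(x)$ be the sign of $\sum_a\xi_a\chi_k(a^{-1}x)$. These sums are standard Gaussians. They are independent at distant points, and their correlation at neighbouring points tends to $1$. So $(\psi_k)$ is a sign sequence, and $\E\,\xi_a\psi_k(x)=\sqrt{2/\pi}\,\chi_k(a^{-1}x)$.

Given $\mc K$, let $B(1,r)$ contain the supports of $z_k$, $k\in\mc K$. Almost surely
\[
\zeta(x)_s=\sum_{a\colon B(a,r)\subseteq F}\xi_a\,W\bigl(\pi(a)z_{\kappa(a)}(a^{-1}x)_s\bigr)
\]
is a flow supported in $F$, and $\E\|\zeta\|^2\leq|F|$. Condition on $\kappa$ and consider the contribution of the index $a$ to $\E\ip{\psi\nabla v}\zeta$. If $\kappa\equiv k$ on $B(a,r)$, it equals $\sqrt{2/\pi}\ip{\chi_k\nabla b}{z_k}\geq c$. In any case it is at least $-C_{\mc K}$. For slow enough $\kappa$ we conclude that
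\[
\E\ip{\psi\nabla v+\nabla U}\zeta=\E\ip{\psi\nabla v}\zeta\geq(c/2-o(1))|F|.
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Colourings which cannot be matched.}\label{sec:colour}

In case (A) we will need selectors for which no Lipschitz mapping can align two independent samples. It is essential that the number of colours is fixed before the slowness.

\begin{lemma}\label{lem:colour}
Assume (A) and let $L'\geq1$, $\delta\in(0,\frac12)$. There is $K\in\N$ such that for every $\varepsilon>0$ there is an $\varepsilon$-slow random partition of $G$ into cells of bounded size with the following property. Let $\omega,\omega'\colon G\to\{1,\dots,K\}$ arise from two independent, uniformly random colourings of the cells. Put
\[
N_{F,R}=\max_g|\{x\in F\colon\omega(x)=\omega'(g(x))\}|,
\]
where $g\colon G\to G$ ranges over the $L'$-Lipschitz, at most $L'$-to-one mappings which displace points of $F$ by at most $R$. Then $\E N_{F,R}\leq(5\delta+o(1))|F|$ for every $R$ and every F\o lner sequence.
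\end{lemma}
\begin{proof}
We test $g$ on the leaves of a random tree, and show that there are too few possibilities for the cells to which they are sent. The parameters are chosen in the order $K,t,k_0,\mc T,R,N$.

\emph{The cells.} Let $V\colon G\to\R^3$ consist of three independent copies of $v$, and let $U$ be uniform in $[0,1)^3$. For a large integer $t$ put $q(x)=\lfloor V(x)/(\delta\sqrt t)+U\rfloor\in\Z^3$. Take an independent tiling $\mc T$. The cells are the fibres of $x\mapsto(\mc T(x),q(x))$. They are $\varepsilon$-slow if $t$ is large and $\mc T$ is slow enough. We regard all pairs in $\mc T\times\Z^3$ as coloured. Choose a maximising $g$ as a function of the cells and colours.

\emph{The tree.} Put $t_k=100^kt$. For $k=1,\dots,N$, take independent copies $a_{k,1},\dots,a_{k,200}$ of $\gamma_{t_k}$ and condition them on the event
\[
|b(a_{k,i})|\leq2\sqrt{t_k},\qquad|b(a_{k,i})-b(a_{k,j})|\geq\sqrt{t_k}\qquad\text{for all }i\neq j.
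\]
By (A), applied at times $t_k$ and $2t_k$, this event has probability at least $\frac12$. Let $x$ be uniform in $F$. These choices are independent of each other and of everything above.

Consider the $200$-ary tree of height $N$, with $l=200^N$ leaves at height $0$. Place its root at $x$. If a node of height $k$ is placed at $y$, place its children at $ya_{k,i}$. Call a leaf at $y$ \emph{matched} if $\omega(y)=\omega'(g(y))$. The expected proportion of matched leaves is $\E N_{F,R}/|F|+o(1)$.

Suppose that the last common ancestor of two leaves has height $k$. Their images under $b$ are at distance at least $\sqrt{t_k}-4\sum_{j<k}\sqrt{t_j}\geq\frac12\sqrt{t_k}$. So they share a cell with probability at most $(2\delta\,10^{-k})^3$. Call a leaf \emph{lonely} if it shares its cell with no other leaf. A given leaf fails to be lonely with probability at most $\sum_k200^k(2\delta\,10^{-k})^3\leq\delta$.

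\emph{Records.} The \emph{record} of $g$ consists of the values of $g$ at nodes of height at least $k_0$, and the values of $q\circ g$ at all nodes. For any finite $A$ and $\Phi\colon G\to\R^3$ we have
\[
\sum_{y\in A}\E|\Phi(y\gamma_j)-\Phi(y)|^2\leq j\sum_{y\in B(A,j)}|\nabla\Phi|^2(y).
\]
This is Ball's Markov type inequality~\cite{Ball}. It follows by applying $1-\lambda^j\leq j(1-\lambda)$ to the eigenvalues of the walk on $B(A,j)$ which stays put instead of exiting.

We use it with $\Phi=V\circ g$, losing a factor $2$ to the conditioning. For all sufficiently late $F$, the increment of $V\circ g$ from a node of height $k$ to a child has second moment at most $Ct_k$. Thus the increment of $q\circ g$ has expected $\ell^1$ norm at most $C10^k/\delta$. There are $200^{1-k}l$ such edges. With probability at least $1-\delta$, the $\ell^1$ norms of all increments of $q\circ g$ therefore sum to at most $Cl/\delta^2$. We then call the record \emph{tame}.

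Condition on $V,U,\mc T,\omega'$ and the tree, and count the tame records of all admissible mappings. The values at nodes of height at least $k_0$ can be chosen in at most
\[
|B(1,R)|\exp\Bigl(C\sum_{k>k_0}200^{1-k}l\,t_k\Bigr)\leq e^l
\]
ways, provided $k_0$ is large in terms of $t$ and $N$ is large in terms of $R$. The increments of $q\circ g$ form an integer vector of dimension at most $6l$ and $\ell^1$ norm at most $Cl/\delta^2$. Hence there are at most $\exp(Cl/\delta^2)$ tame records.

\emph{Conclusion.} A record predicts a cell for the image of each leaf: combine the recorded value of $q\circ g$ with the tile containing the image of the leaf's ancestor of height $k_0$. The prediction for a leaf at $y$ is correct unless $B(g(y),2L't_{k_0})$ meets two tiles. For slow enough $\mc T$ and late $F$, this has probability at most $\delta$.

For a fixed record, the probability over $\omega$ that at least $\delta l$ lonely leaves receive the $\omega'$-colour of their predicted cell is at most $2^lK^{-\delta l}$. Choose $K$ with $2e^{C/\delta^2}K^{-\delta}\leq\delta$. Then, with probability at least $1-\delta$, this happens for no tame record. Outside two events of probability at most $\delta$, there are thus at most $\delta l$ matched leaves which are lonely and correctly predicted. The expected proportion of matched leaves is at most $5\delta$.
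\end{proof}

\section{Finite obstructions to bilipschitz equivalence.}\label{sec:finite}

This section is devoted to Theorem~\ref{thm:finite}. Throughout, we suppose that it fails for some $L$. Thus every cofinite set containing $X_0$ is the image of an $L$-bilipschitz mapping defined on $G$.

The plan is as follows. We measure a bilipschitz mapping $f$ by the energy of $v\circ f$ which survives bounded corrections. Let $\Lambda(\rho)$ be the best upper bound on this energy which can be enforced by prescribing an image of density $\rho$. Alternating two densities according to Lemma~\ref{lem:laminate} lets us change the density without increasing $\Lambda$. Alternating them according to Lemma~\ref{lem:nongrad} gives a strict improvement. These two facts are incompatible. The idea of forcing a definite gain at every new scale goes back to~\cite{BK,McM}, where it is applied to the stretch of line segments.

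\begin{define}
Call a finite set $F$ \emph{ample} if $|F|\geq20$ and $|X_0\cap F|\leq|F|/10$. This holds whenever $|\partial F|/|F|$ is small enough. For ample $F$, $\rho\in[\frac15,\frac45]$ and $\lambda>0$ let
\[
\mc E_{\rho,\lambda}(F)=\min_Y\max_f\min_w\sum_{y\in f^{-1}(F)}\bigl(|\nabla(v\circ f+w)|^2+\lambda w^4\bigr)(y).
\]
Here $X_0\cap F\subseteq Y\subseteq F$ with $|Y|=\lfloor\rho|F|\rfloor$; the mapping $f\colon G\to G$ is an $L$-bilipschitz embedding with $f(G)\supseteq X_0$ and $f(G)\cap F=Y$; and $w$ is a real function supported in $f^{-1}(F)$. Put
\[
\Lambda(\rho)=\inf_{\lambda>0}\ \limsup_{\substack{F\text{ connected}\\|\partial F|/|F|\to0}}\frac{\rho\,\E\mc E_{\rho,\lambda}(F)}{|F|}.
\]
\end{define}

Our supposition ensures that some $f$ exists. Up to left translation of its domain, $f$ has only finitely many relevant restrictions. So the extrema are attained and can be chosen measurably. Taking $w=0$ gives
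\begin{equation}\label{eq:trivial}
\mc E_{\rho,\lambda}(F)\leq\sum_{x\in F}\osc_L(x)^2,\qquad\text{whence}\qquad0\leq\Lambda(\rho)\leq C.
\end{equation}

\subsection*{Combining two densities.}
Fix $\rho_\pm\in[\frac15,\frac45]$ and let $\rho=\frac12(\rho_++\rho_-)$. Take either the sign sequence of Lemma~\ref{lem:laminate} and $\alpha=1$, or that of Lemma~\ref{lem:nongrad}, $h_k=0$ and $\alpha=0$. Put
\[
\Lambda^*=\tfrac{1+\alpha}2\Lambda(\rho_+)+\tfrac{1-\alpha}2\Lambda(\rho_-).
\]
Choose a F\o lner sequence of connected ample sets $F=F_n$ with
\begin{equation}\label{eq:Fn}
\rho\,\E\mc E_{\rho,1/n}(F_n)\geq(\Lambda(\rho)-1/n)|F_n|.
\end{equation}
Let $\eta\in(0,1)$. Choose $\lambda,\delta_0\in(0,1)$ so that every connected $T$ with $|\partial T|\leq\delta_0|T|$ is ample and satisfies
\begin{equation}\label{eq:tiles}
\rho_\pm\E\mc E_{\rho_\pm,\lambda}(T)\leq(\Lambda(\rho_\pm)+\eta)|T|.
\end{equation}
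Set $\tau=\eta^2\lambda$. We will next choose a tiling $\mc T$, independent of everything else, and last of all a selector $\kappa$.

\begin{construction}\label{constr}
Call a tile $T\subseteq F$ \emph{good} if $|\partial T|\leq\delta_0|T|$ and $\psi$ is constant on $T$. Write $\rho_T=\rho_\pm$ according to this constant. Define $Y\subseteq F$ provisionally by taking a minimiser for $\mc E_{\rho_T,\lambda}(T)$ in each good tile, together with all points of $F$ outside good tiles.

Let $\Delta=\bigl||Y|-\lfloor\rho|F|\rfloor\bigr|$. Discard good tiles one at a time until their total size reaches $20\Delta$ or none remains. Call the other good tiles \emph{retained}. Each discarded tile $T$ has room to add $|T|/20$ points, or to remove as many points outside $X_0$. As $F$ is also ample, we can alter $Y$ outside the retained tiles so that $Y\supseteq X_0\cap F$ and $|Y|=\lfloor\rho|F|\rfloor$.

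For this $Y$, let $f$ attain the maximum in the definition of $\mc E_{\rho,1/n}(F)$, and put $D=f^{-1}(F)$. For each retained $T$, define $w$ on $f^{-1}(T)$ as the minimiser corresponding to $f$ in the definition of $\mc E_{\rho_T,\lambda}(T)$. Put $w=0$ elsewhere. With $h(x)=h_{\kappa(x)}(x)$, define
\begin{gather*}
\Psi=\psi\circ f,\qquad J=\rho+\tfrac12(\rho_+-\rho_-)\Psi,\qquad\sigma=\Psi/J,\qquad\beta=1+\alpha\Psi,\\
u=v\circ f+w,\qquad\tilde u=(v+h)\circ f+\beta w.
\end{gather*}
Finally, let $p(x)$ be a nearest point of $f(G)$ to $x$, and let $\bar f=f^{-1}\circ p$. Then $\dist(x,p(x))\leq40$, and $\bar f$ is $C$-Lipschitz and at most $C$-to-one.
\end{construction}

\begin{lemma}\label{lem:constr}
If $\mc T$ is slow enough, the following hold for fine selectors.
\begin{enumerate}[(i)]
\item $\M_{D^r}[w^4+|\nabla\tilde u|^4]\leq C/\lambda$ for every $r$, where $D^r=f^{-1}(B(F,r))$.
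\item $\M_D[|\nabla\tilde u-\beta\nabla u|^2]\leq\tau$.
\item $\M_D[\beta J|\nabla u|^2]\leq\Lambda^*+C\eta$.
\item $|\M_D[\sigma\cdot(q\circ f)]-\M_F[\psi q]|\leq C\tau+C_{\mc T}\M_F[|\nabla q|]$ for all random $q\colon G\to[-1,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $x\in F$ \emph{exceptional} unless $B(x,L)$ lies in one retained tile. We first arrange that the expected proportion of exceptional points is asymptotically at most $\tau$.

For slow $\mc T$, the expected proportion of points within distance $L$ of another tile is as small as we like. The number of these points bounds the number of tiles in $F$. It also bounds $\delta_0$ times the total size of the tiles in $F$ with $|\partial T|>\delta_0|T|$. Tiles which cross $\partial F$ cover $o(|F|)$ points. For fine selectors, $\psi$ is constant on $\mc T(x)$ with probability as close to $1$ as we like. Finally, $\Delta$ is at most the number of points outside good tiles, plus the number of good tiles, plus $1+|\sum_F\psi|$. Conditioning on $\kappa$ and using property (c) gives $\E|\sum_F\psi|=o(|F|)$. So the discarded tiles also cover as small a proportion as we like.

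By~\eqref{eq:trivial}, $\lambda\E\sum_Gw^4\leq C|F|$. For fine selectors, $\sup_x\E|\nabla h-\alpha\psi\nabla v|^4(x)$ is arbitrarily small and $\psi$ is arbitrarily slow. Summing along geodesics from $f(y)$ to $f(ys)$, we see that $\M_{D^r}[|\nabla((v+h)\circ f)-\beta\nabla(v\circ f)|^4]$ is arbitrarily small, uniformly in $r$. This gives (i). The field $\nabla(\beta w)-\beta\nabla w$ is supported on the edges where $\Psi$ changes, so H\"older's inequality gives (ii).

In (iii), the points $y$ with $f(y)$ exceptional contribute at most $C\sqrt{\tau/\lambda}=C\eta$, again by H\"older's inequality. The sum over the other points is at most
\[
\sum_T\sum_\pm1_{\{\psi(x_T)=\pm1\}}(1\pm\alpha)\rho_\pm\mc E_{\rho_\pm,\lambda}(T).
\]
Here $T\subseteq F$ ranges over the tiles with $|\partial T|\leq\delta_0|T|$, and $x_T\in T$ is determined by $T$. Given $v$ and $\mc T$, each indicator has expectation $\frac12$. Now~\eqref{eq:tiles} gives (iii).

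For (iv), a retained tile contributes $\pm\sum_T(1_Y/\rho_T-1)q$ to the difference of the two sums. Since $T$ is connected and $|Y\cap T|=\lfloor\rho_T|T|\rfloor$, this is at most $5+C_{\mc T}\sum_T|\nabla q|$ in absolute value. Every retained tile contains an exceptional point, and each remaining point of $F$ is exceptional and contributes at most $5$.
\end{proof}

We fix such a $\mc T$. The central step is to replace $\tilde u$ by a function whose energy is distributed between the two signs in proportion to their volumes.

\begin{lemma}\label{lem:equi}
For arbitrarily fine selectors there are random functions $\bar u$ with
\begin{enumerate}[(i)]
\item $\M_D[|\bar u-v\circ f|^4+|\nabla\bar u|^4]<\infty$,
\item $\M_D[|\nabla\bar u|^2]\leq\M_D[\ip{\nabla\tilde u}{\nabla\bar u}]+\eta$,
\item $|\M_D[\sigma|\nabla\bar u|^2]|\leq C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof in case (A)]
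We average $\tilde u$ over the selectors which lead to nearly the same $f$.

Choose $L'\leq C$ so that $f'\circ\bar f$ is $L'$-Lipschitz and at most $L'$-to-one for any two outcomes $f,f'$ of Construction~\ref{constr}. Take $K$ from Lemma~\ref{lem:colour} with $\delta=\tau/5$. Choose large, rapidly increasing indices $k_1<\dots<k_K$, then a very small $\varepsilon$, and put $\kappa(x)=k_{\omega(x)}$. Such selectors can be arbitrarily fine. Let $N_0$ bound the size of the cells, and let $\mc A$ be the $\sigma$-algebra generated by all randomness except the colours.

\emph{Classes of colourings.} For an integer $R$, let $P\subseteq F$ be maximal with pairwise distances greater than $2R$. By (F1), $|P|\leq CR^{-3}|F|$ for late $F$. Translating the domain of $f$, we may assume that $\bar f$ sends a fixed point of $P$ to $1$. Since $F$ is connected, $P$ is connected by steps of length at most $4R+1$. So there are at most $\exp(CR^{-2}|F|)$ possibilities for $\bar f|_P$, which we call the \emph{class} of $\omega$.

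Let $\mc B$ be generated by $\mc A$ and the class. Let $\omega'$ be a conditionally independent copy of $\omega$ given $\mc B$, and mark the objects obtained from it with primes. Then $g=f'\circ\bar f$ displaces points of $F$ by at most $CR$, and $g\circ f=f'$.

For fixed $\omega'$, recolouring a cell $Q$ in $\omega$ changes $N_{F,CR}$ by at most $|Q\cap F|$, and $\sum_Q|Q\cap F|^2\leq N_0|F|$. For an unconditioned colouring, the bounded differences inequality~\cite{McD} therefore gives $\E\exp(t(N_{F,CR}-\E N_{F,CR}))\leq\exp(t^2N_0|F|/8)$ for all $t$. By Jensen's inequality, conditioning on a class of probability $\theta$ raises the mean by at most $(N_0|F|\log(1/\theta))^{1/2}$. The mean of $\log(1/\theta)$ is at most the logarithm of the number of classes. Fixing $R$ large and using Lemma~\ref{lem:colour}, we obtain
\begin{equation}\label{eq:nomatch}
\M_F[1_{\{\omega=\omega'\circ g\}}]\leq\tau+C\sqrt{N_0}/R\leq2\tau.
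\end{equation}

\emph{Decorrelation.} We claim that
\begin{equation}\label{eq:decor}
\M_{D\cap D'}[\sigma\sigma']\leq C\tau.
\end{equation}
As $|D\triangle D'|=o(|F|)$, we may sum over either $D$ or $D'$. Points with $\omega\circ f=\omega'\circ f'$ contribute at most $50\tau$, by~\eqref{eq:nomatch}. By symmetry it remains to treat those with $\omega\circ f<\omega'\circ f'$. They contribute $5\M_D[\sigma\cdot(q\circ f)]$, where
\[
q=\sum_{i=1}^Kq_i,\qquad q_i=\tfrac15\,1_{\{\omega=i<\omega'\circ g\}}\cdot(\sigma'\circ\bar f).
\]
The function $q_i$ changes along an edge only if $\omega$, $\omega'\circ g$ or some $\psi_{k_j}\circ g$ with $j>i$ does. Hence $\M_F[|\nabla q_i|]\leq C(\varepsilon+\sum_{j>i}\varepsilon_{k_j})$. Moreover $\psi q=\sum_i\psi_{k_i}q_i$. Lemmas~\ref{lem:constr}(iv) and~\ref{lem:cancel} give
\[
|\M_D[\sigma\cdot(q\circ f)]|\leq C\tau+C\sum_i(C_{\mc T}+C_{k_i,\tau/K})\Bigl(\varepsilon+\sum_{j>i}\varepsilon_{k_j}\Bigr).
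\]
This is at most $C\tau$ if each $k_j$ is large in terms of its predecessors and $\varepsilon$ is small. So~\eqref{eq:decor} holds.

\emph{Averaging.} Let $\hat D$ be the union of the sets $D$ over all colourings in the class of $\omega$. It is $\mc B$-measurable, and $D\subseteq\hat D\subseteq D^{CR}$. On $B(\hat D,1)$ define $\bar u=\E[\tilde u\mid\mc B]$. By Jensen's inequality, $\M_{\hat D}[|\nabla\bar u|^4]\leq C/\lambda$. Further, $\bar u-v\circ f$ is the average over $\omega'$ of
\[
h'\circ f'+\beta'w'+(v\circ f'-v\circ f).
\]
The first term is bounded and the last is at most $\osc_{CR}\circ f$ in absolute value. This proves (i).

Since $|\hat D\setminus D|=o(|F|)$ and fourth moments are bounded, we may replace $D$ by $\hat D$ in quadratic averages. Now (ii) holds, even with equality and without $\eta$, by the definition of conditional expectation. For (iii) let $\bar\sigma=\E[\sigma1_D\mid\mc B]$. Then $\M_{\hat D}[\bar\sigma^2]$ is the left-hand side of~\eqref{eq:decor}, so
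\[
|\M_D[\sigma|\nabla\bar u|^2]|=|\M_{\hat D}[\bar\sigma|\nabla\bar u|^2]|\leq C\sqrt{\tau/\lambda}=C\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof in case (B)]
This time we take $\kappa\equiv k$, with $k$ large, and approximate the harmonic part of $\nabla\tilde u$.

For $y\in G$ let $\Xi(y)=(\nabla\tilde u(ya),\sigma(ya))_{a\in G}$, a point of $\Omega=(\R^S\times[-5,5])^G$. By Lemma~\ref{lem:constr}(i), the laws of $\Xi(y)$, with $y$ uniform in $D$, are tight. Their limit $\nu$ along $\mc U$ is shift invariant, because $|\partial D|=o(|D|)$. Let $\pi$ now denote the action on functions on $\Omega$ given by moving the root from $y$ to $ya$, and write $\nabla q=(\pi(s)q-q)_{s\in S}$. Denote the two coordinates at $1$ by $\Gamma$ and $\sigma$. Then $\int|\Gamma|^4\,d\nu\leq C/\lambda$. Call a function on $\Omega$ \emph{local} if it is bounded, continuous and depends on finitely many coordinates.

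Let $\Theta$ be the component of $\Gamma$ orthogonal to $\{\nabla q\colon q\in L^2(\nu)\}$. Being a limit of gradients, $s\mapsto\Gamma_s$ extends to a cocycle of $\pi$. Hence $s\mapsto\Theta_s$ also extends to a cocycle $b_1$. The orthogonality says precisely that $b_1$ is harmonic. The space $\mc L$ is defined by countably many linear relations, each involving finitely many values. So (B) implies that $a\mapsto b_1(a)(\xi)$ lies in $\mc L$ for $\nu$-almost every $\xi$. Consequently,
\[
e=\sum_am(a)\pi(a)|\Theta|^2
\]
is invariant and $|\Theta|^2\leq Ce$.

For bounded invariant $q\geq0$, the field $q\Theta$ is also orthogonal to all gradients. Thus $\int qe=\int q|\Theta|^2=\int q\ip\Theta\Gamma$, and so $\int qe\leq\int q|\Gamma|^2$. Taking for $q$ the truncations of $e$ shows that $\|e\|_{L^2}\leq C/\sqrt\lambda$.

For a local $q$ with $|q|\leq1$, apply Lemmas~\ref{lem:constr}(iv) and~\ref{lem:cancel} to $q\circ\Xi\circ\bar f$. We get
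\[
\Bigl|\int\sigma q\,d\nu\Bigr|\leq C\tau+C_{\mc T,k,\tau}\int|\nabla q|\,d\nu.
\]
By approximation this holds for all measurable $q$ with $|q|\leq1$. Hence the conditional expectation of $\sigma$ on the invariant sets has $L^1$ norm at most $C\tau$ and, being bounded, $L^2$ norm at most $C\sqrt\tau$. This gives $|\int\sigma e|\leq C\eta$. Also,
\[
\Bigl|\int\sigma(|\Theta|^2-e)\Bigr|=\Bigl|\sum_am(a)\int(\sigma-\pi(a^{-1})\sigma)|\Theta|^2\Bigr|\leq C\sqrt{\varepsilon_k/\lambda}\leq\eta
\]
for large $k$. So $|\int\sigma|\Theta|^2|\leq C\eta$, while $\int|\Theta|^2=\int\ip\Gamma\Theta$.

Choose a local $q$ with $\Gamma+\nabla q$ sufficiently close to $\Theta$ in $L^2(\nu)$, and put $\bar u=\tilde u+q\circ\Xi$. Then (i) is clear. The fourth moment bound lets quadratic averages pass to the limit, which gives (ii) and (iii).
\end{proof}

\begin{prop}\label{prop:two}
Let $\rho_\pm\in[\frac15,\frac45]$ and $\rho=\frac12(\rho_++\rho_-)$. Then
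\begin{enumerate}[(a)]
\item $\Lambda(\rho)\leq\Lambda(\rho_+)$;
\item $\Lambda(\rho)\leq\frac12(\Lambda(\rho_+)+\Lambda(\rho_-))-c(\rho_+-\rho_-)^2$.
\end{enumerate}
\end{prop}
\begin{proof}
Take a selector for which Lemmas~\ref{lem:constr} and~\ref{lem:equi} hold. Recall that $f$ is a maximiser for $Y$. We may therefore bound $\mc E_{\rho,1/n}(F)$ using $f$ and the correction $(\bar u-v\circ f)1_D$. By Lemma~\ref{lem:equi}(i), the penalty term and the contribution of $\partial D$ vanish in the limit. So~\eqref{eq:Fn} gives
\begin{equation}\label{eq:lower}
\Lambda(\rho)\leq\rho\,\M_D[|\nabla\bar u|^2].
\end{equation}
Put $Q=J\nabla u-\rho\nabla\bar u$ and expand
\[
\frac\beta J|Q|^2=\beta J|\nabla u|^2-2\rho\ip{\beta\nabla u}{\nabla\bar u}+\rho^2\frac\beta J|\nabla\bar u|^2.
\]
We apply $\M_D$. The first term is at most $\Lambda^*+C\eta$. Lemma~\ref{lem:constr}(ii),(iii) and Lemma~\ref{lem:equi}(ii) show that $\M_D[|\nabla\tilde u|^2]$ and $\M_D[|\nabla\bar u|^2]$ are at most $C$, and then that the second term is at most $-2\rho\M_D[|\nabla\bar u|^2]+C\eta$. Writing $d=\frac12(\rho_+-\rho_-)$, we have $\beta/J=1/\rho+(\alpha-d/\rho)\sigma$. By Lemma~\ref{lem:equi}(iii), the third term is thus at most $\rho\M_D[|\nabla\bar u|^2]+C\eta$. Together with~\eqref{eq:lower},
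\begin{equation}\label{eq:main}
\Lambda(\rho)+\M_D\Bigl[\frac\beta J|Q|^2\Bigr]\leq\Lambda^*+C\eta.
\end{equation}
Taking $\alpha=1$ and letting $\eta\to0$ proves (a).

For (b) take $\alpha=0$, so that $\beta/J\geq1$. Put
\[
U_0=d\,\Psi w+\rho(u-\bar u),\qquad Q'=d\,\Psi\nabla(v\circ f)+\nabla U_0.
\]
Then $(Q'-Q)(y)_s=d\,(\Psi(ys)-\Psi(y))w(ys)$. For fine selectors, H\"older's inequality gives $\M_D[|Q'|^2]\leq2\M_D[|Q|^2]+\eta$.

Let $U=U_0\circ\bar f+d\,\psi\cdot(v\circ p-v)$. For a suitable $r\leq C$, let $F^-=\{x\colon B(x,r)\subseteq F\}$. Given $x\in F^-$ and $s\in S$, sum $Q'$ along a geodesic from $\bar f(x)$ to $\bar f(xs)$. These geodesics lie in $D$ and have length at most $C$, and each edge belongs to at most $C$ of them. If $\psi$ is constant on $B(x,r)$, the sum telescopes to $(d\,\psi\nabla v+\nabla U)(x)_s$. Otherwise it differs from this value by at most $C\osc_r(x)$. For fine selectors, Lemma~\ref{lem:nongrad} applied to $F^-$ now gives
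\[
c_0d^2\leq\M_{F^-}[|d\,\psi\nabla v+\nabla U|^2]\leq C\M_D[|Q'|^2]+\eta\leq C\M_D[|Q|^2]+C\eta.
\]
Lemma~\ref{lem:equi} supplies selectors which are this fine. Inserting the last estimate into~\eqref{eq:main} and letting $\eta\to0$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Proposition~\ref{prop:two}(a), with $\rho_+=0.5$ and $\rho_-\in\{0.3,0.7\}$, gives $\Lambda(0.4),\Lambda(0.6)\leq\Lambda(0.5)$. Part (b) gives $\Lambda(0.5)<\frac12(\Lambda(0.4)+\Lambda(0.6))$. This contradiction refutes the supposition made at the start of the section.
\end{proof}

\section{Continuum many BL equivalence classes.}\label{sec:plant}

It remains to distribute the obstructions sparsely, in the manner of~\cite{DK}. Let $Z_k$ be the set given by Theorem~\ref{thm:finite} for $L=k$. We first localise its defining property.

\begin{lemma}\label{lem:local}
For all sufficiently large $R$ there is no $k$-bilipschitz mapping $f\colon B(1,R)\to G\setminus Z_k$ with $f(1)=1$ whose image contains $B(1,R/k)\setminus Z_k$.
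\end{lemma}
\begin{proof}
Otherwise, as balls are finite, a sequence of such mappings with $R\to\infty$ converges pointwise to a $k$-bilipschitz mapping $G\to G\setminus Z_k$. The preimages of a given $x$ stay in $B(1,k|x|)$, so the limit is surjective. This contradicts the choice of $Z_k$.
\end{proof}

\begin{construction}\label{constr:nets}
Choose an increasing sequence of integers $R_k\geq40$ such that $Z_k\subseteq B(1,R_k)$ and Lemma~\ref{lem:local} holds with $R=R_k$. Put $s_k=R_k+\sum_{j\leq k}|Z_j|$. Starting from $n_0=0$, choose integers $n_k$ with
\[
n_k\geq10k(n_{k-1}+s_k),\qquad\phi(n_k/4)\geq4s_k.
\]
Let $1=x_0,x_1,x_2,\dots$ be a geodesic ray. Define the patches $P_k=x_{n_k}Z_k$ and, for $I\subseteq\N$, the set $X_I=G\setminus\bigcup_{k\in I}P_k$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Every point of $P_k$ is within distance $40$ of a point of $x_{n_k}X_0$, and that point lies in no patch. So each $X_I$ is a separated net.

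Suppose that $I\setminus I'$ is infinite and $f\colon X_{I'}\to X_I$ is a bilipschitz bijection. For large $k\in I\setminus I'$, the mapping $f$ is $k$-bilipschitz and $y=f^{-1}(x_{n_k})$ satisfies $n_k/k\leq|y|\leq kn_k$. By the growth of $(n_k)$, neither $B(y,R_k)$ nor $B(x_{n_k},R_k)$ meets a patch other than $P_k$. In particular $B(y,R_k)\subseteq X_{I'}$. Now $a\mapsto x_{n_k}^{-1}f(ya)$ contradicts Lemma~\ref{lem:local}.

For the displacement bound, let $A$ be the union of the ray and the patches $P_k$, $k\in I$. List $A$ as $a_0,a_1,\dots$ and $A\cap X_I$ as $a_0',a_1',\dots$, both in order of distance from $1$. Sending $a_i$ to $a_i'$ and fixing $G\setminus A$ defines a bijection $G\to X_I$. It fixes $a_i$ for $i<n_1/2$. Let $n_k/2\leq i<n_{k+1}/2$. Counting points gives $i-s_k\leq|a_i|\leq i\leq|a_i'|\leq i+s_k$. Moreover, $a_i'$ lies on the ray and $\dist(a_i,x_{|a_i|})\leq2R_k$. Hence $\dist(a_i,a_i')\leq4s_k\leq\phi(|a_i|)$.
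\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Whyte's theorem~\cite{Whyte}, a quasi-isometry between non-amenable, uniformly discrete spaces of bounded geometry is at bounded distance from a bilipschitz bijection. This covers non-amenable $G$.

If $G$ is virtually cyclic, a separated net $X$ has a quasi-isometry to $\Z$. Enumerating $X$ by $\Z$ in the order of its values gives a bijective quasi-isometry, which is bilipschitz.

If $G$ contains $\Z^2$ with finite index, every separated net of $\Z^2$ is one of $G$. By scaling and rounding, every separated net of $\R^2$ is BL equivalent to such a net. So there are continuum many classes, by~\cite{Mag}.

In all remaining cases Theorem~\ref{thm:family} applies, and there are continuum many subsets of $\N$ with pairwise infinite symmetric differences. There cannot be more classes, because $G$ is countable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
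Every separated net of the universal cover is a uniformly discrete space of bounded geometry quasi-isometric to $G=\pi_1(M)$. So the first two paragraphs of the preceding proof apply to it. Conversely, an orbit mapping is a bilipschitz embedding of $G$ which sends separated nets to separated nets.
\end{proof}

\end{document}
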